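# Hörmander's condition implies the noncommutative weak type (1,1) inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $L_2$-bounded singular integral whose scalar kernel satisfies the classical Hörmander condition is of weak type $(1,1)$ on matrix-valued functions, with a constant independent of the matrix size. The same holds for any semifinite von Neumann algebra. This answers a question posed by Parcet in 2009, which had been settled only for convolution kernels. The theorem holds on every doubling metric measure space. Under the usual size condition, it also holds for nondoubling measures on all geometrically doubling, upper doubling spaces. The proof rests on a new inequality for the off-diagonal part of the noncommutative Calderón–Zygmund decomposition, obtained from the coarea formula and an upcrossing argument. We also treat square functions and maximal truncations.

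## 1. Introduction

Let $(\mathcal M,\tau)$ be a von Neumann algebra with a normal semifinite faithful trace, for example the $m\times m$ matrices. For a $\sigma$-finite measure space $(Y,\nu)$, let $\operatorname{tr}=\nu\otimes\tau$ be the trace on $L_\infty(Y)\bar\otimes\mathcal M$. Put
$$\|h\|_p=(\operatorname{tr}|h|^p)^{1/p},\qquad \omega(h,s)=\operatorname{tr}1_{(s,\infty)}(|h|),\qquad \|h\|_{1,\infty}=\sup_{s>0}s\,\omega(h,s).$$

Let $(X,d)$ be a metric space with a nonzero Borel measure $\mu$ that is finite on balls. A bounded operator $T$ on $L_2(\mu)$ *has kernel* $k$ if, for every bounded function $a$ with bounded support,
$$Ta(x)=\int k(x,y)a(y)\,d\mu(y)\qquad\text{for a.e. }x\notin\operatorname{supp}a,$$
with absolute convergence. *Hörmander's condition*, with a fixed $\kappa\ge1$ (usually $\kappa=2$), is
$$\sup_{y\ne y'}\int_{d(x,y)>\kappa d(y,y')}|k(x,y)-k(x,y')|\,d\mu(x)\le H. \tag{1}$$

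On $\mathbb R^n$, condition (1) implies that $T$ is of weak type $(1,1)$ on scalar functions. We also write $T$ for $T\otimes\mathrm{id}_{\mathcal M}$. Parcet [Pa1, Remark 5.5] asked whether (1) implies $\|Tf\|_{1,\infty}\le C\|f\|_1$ for $\mathcal M$-valued $f$. His ICM 2026 survey [Pa2, Remark 1.3] lists this as one of two remaining open problems of noncommutative Calderón–Zygmund theory.

### Previous results

- Parcet [Pa1] proved the inequality for kernels with Lipschitz regularity. Cadilhac [Ca] simplified the proof.
- Conde-Alonso, Mei and Parcet [CMP] began the matrix-valued theory for nondoubling measures under Hörmander's condition. They obtained $L_\infty\to\mathrm{BMO}$ and $L_p$ bounds for measures admitting suitable filtrations. Conde-Alonso and Parcet [CP] obtained such bounds for all measures of polynomial growth, assuming also the size condition. Neither paper gives the matrix-valued weak $L_1$ endpoint.
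- Cadilhac, Conde-Alonso and Parcet [CCP] proved the endpoint under a stronger, $L_2$ form of (1), both for Lebesgue measure and for measures of polynomial growth. Hong, Lai and Xu [HLX] treated maximal truncations under a similar condition. Lai and Xu [LX] treated a particular class of $L_1$ integral conditions.
- Hong, Wang, Wang and Xu [HWWX] proved the endpoint under (1) for *convolution* operators on $\mathbb R^n$, together with maximal versions. Their proof uses translation invariance, and they state that they do not know how to obtain its key bound for general kernels.

### Results

A metric space is *geometrically doubling* if every ball is covered by a bounded number of balls of half the radius. Following Hytönen [Hy], $\mu$ is *upper doubling* if there is a positive function $V(x,r)$, nondecreasing in $r$, such that
$$\mu(B(x,r))\le V(x,r),\qquad V(x,2r)\le C_0V(x,r).$$
This includes all measures of polynomial growth, with $V(x,r)=Cr^s$.

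Let $\mathcal S$ be the ideal of elements of $\mathcal M$ whose support has finite trace. A *test function* is a finite sum $\sum a_i\otimes x_i$, where $x_i\in\mathcal S$ and each $a_i$ is bounded with bounded support. Test functions are dense in $L_1$.

**Theorem A.** *Let $T$ be bounded on $L_2(X,\mu)$, with a kernel satisfying (1). Assume one of the following.*

*(a) The measure $\mu$ is doubling. In this case put $A=0$.*

*(b) The space $X$ is geometrically doubling, $\mu$ is upper doubling, and $|k(x,y)|\le A/V(y,d(x,y))$.*

*Then for every $(\mathcal M,\tau)$ and every test function $f$,*
$$\|Tf\|_{1,\infty}\le C\,(\|T\|_{2\to2}+H+A)\,\|f\|_1 .$$
*The constant $C$ depends only on $\kappa$ and the doubling constants. Hence $T$ extends to a bounded map $L_1\to L_{1,\infty}$.*

Part (a) for $\mathbb R^n$ answers Parcet's question in full. Part (b) gives the weak $L_1$ endpoint of the nondoubling matrix-valued theory under the same kernel conditions as in the scalar case.

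The size condition in (b) cannot be dropped, even for scalar functions. For the Gaussian measure on $\mathbb R$, the kernel $1_{\{|x|<1\}}\log(2+|y|)$ satisfies (1) with $\kappa=2$. It defines an $L_2$-bounded rank-one operator that is not of weak type $(1,1)$.

The second result removes the convolution hypothesis from [HWWX, Theorem 1.2] and the $L_2$ regularity hypothesis from [HLX, Theorem 1.1]. A family $(T_\varepsilon)$ has *weak type $(p,p)$ with constant $K$* if, for all $f\in L_p$ and $s>0$, there is a projection $e$ such that
$$\sup_\varepsilon\|e\,(T_\varepsilon f)\,e\|_\infty\le s,\qquad \operatorname{tr}(1-e)\le (K\|f\|_p/s)^p.$$

**Theorem B.** *Let $k$ be a kernel on $\mathbb R^n$ with $|k(x,y)|\le A|x-y|^{-n}$ that satisfies (1) for Lebesgue measure and $\kappa=2$. Put*
$$T_\varepsilon f(x)=\int_{|x-y|>\varepsilon}k(x,y)f(y)\,dy.$$
*Suppose that, on $\mathcal M$-valued functions, $(T_\varepsilon)_{\varepsilon>0}$ has weak type $(p,p)$ with constant $K$ for some $1<p<\infty$. Then it has weak type $(1,1)$ with constant $C_{n,p}(A+H+K)$.*

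Both theorems follow from results for arbitrary atomic filtrations, proved in Sections 2–4. Section 7 gives two further consequences. We do not treat kernels that fail to commute with $\mathcal M$. Nor do we claim a non-convolution version of the maximal theorem for general families in [HWWX, Theorem 1.1].

### The idea

We use Cuculescu's projections [Cu] and the decomposition of [CCP]. Its off-diagonal part is a sum of mean-zero functions $o_S$ indexed by cubes. The classical argument would need $\sum_S\|o_S\|_1\lesssim\|f\|_1$, which is not available.

We estimate $\|\int\varphi\sum_So_S\|_1$ as a whole, with $\varphi=k(x,\cdot)$. The coarea formula reduces this to $\varphi=1_E$. We then mark the cubes at which the density of $E$ completes a crossing between $1/5$ and $4/5$. The sum splits into two parts. One is a difference of two positive operators, so it is controlled by a trace. The other consists of terms attached to the crossings, and these decay geometrically.

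We use the following standard facts [FK] about a projection $e$ and numbers $s,s'\ge0$:
$$\omega(h+h',s+s')\le\omega(h,s)+\omega(h',s'),\qquad \omega(eh,0),\ \omega(he,0)\le\operatorname{tr}e.$$
We also use Chebyshev's inequality $\omega(h,s)\le s^{-p}\|h\|_p^p$.

## 2. Trees and Cuculescu's projections

Let $(\Omega,\mu)$ be a finite measure space. A *tree* is a sequence $\mathcal T_0=\{\Omega\},\mathcal T_1,\mathcal T_2,\dots$ of finite or countable partitions of $\Omega$ into sets of positive measure. Each partition refines the previous one, and together they generate the $\sigma$-algebra. All of this is understood modulo null sets.

The members of the partitions are called *nodes*. Nodes at different levels are regarded as distinct even if they coincide as sets. We write $\widehat S$ for the parent of $S$, and $S\le R$ if $S$ is $R$ or a descendant of $R$. Put $u_S=1_S/\mu(S)$. No bound on $\mu(\widehat S)/\mu(S)$ is assumed.

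Let $(Y,\nu)$ be $\sigma$-finite. A *system of halos* assigns to each node $Q$ a measurable set $Q^*\subset Y$, with $\Omega^*=Y$ and $Q^*\subset\widehat Q^{\,*}$. We consider linear maps $T$ from the span of the $u_Q$ to measurable functions on $Y$ such that
$$\int_{Y\setminus Q^*}|T(u_L-u_{\widehat Q})|\,d\nu\le H\qquad\text{whenever }L\le Q\ne\Omega. \tag{2}$$
For every node $Q$, this implies
$$\int_{Y\setminus Q^*}|T(u_L-u_{L'})|\,d\nu\le 2H\qquad(L,L'\le Q). \tag{3}$$

**Theorem C.** *Suppose that $\nu(Q^*)\le\beta\mu(Q)$ for all nodes $Q$, and that $T:L_2(\Omega)\to L_2(Y)$ is bounded and satisfies (2). Then for all $f\in L_\infty(\Omega)\otimes\mathcal S$,*
$$\|Tf\|_{1,\infty}\le C\big(\sqrt\beta\,\|T\|_{2\to2}+H\big)\|f\|_1,$$
*where $C$ is an absolute constant.*

Call $f$ *elementary* if, for some $N$, it is a finite sum $\sum_{L\in\mathcal T_N}1_L\otimes f_L$ with $f_L\in\mathcal S$. Fix a positive elementary $f$ and $\lambda>0$. From now until the proof of Theorem C we consider only nodes of level at most $N$. Those of level $N$ are the *leaves*.

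Let $f_S$ be the average of $f$ over $S$. Starting from $q_{\widehat\Omega}=1$, define
$$p_S=1_{(\lambda,\infty)}(q_{\widehat S}f_Sq_{\widehat S}),\qquad q_S=q_{\widehat S}-p_S .$$
These are Cuculescu's projections. Only finitely many $p_S$ are nonzero, and the $p_S$ along any branch are mutually orthogonal. The spectral theorem gives
$$q_Sf_Sq_S\le\lambda,\qquad p_Sf_Sq_S=0,\qquad \lambda p_S\le p_Sf_Sp_S. \tag{4}$$

Define functions on $\Omega$ by
$$a_S=1_S\,p_Sfp_S,\qquad o_S=1_S\,(p_Sfq_S+q_Sfp_S),\qquad h=\sum_{L\text{ leaf}}1_L\,q_Lfq_L .$$
By (4), $\int o_S\,d\mu=0$. On $S$ we have $q_{\widehat S}fq_{\widehat S}-q_Sfq_S=a_S+o_S$. Telescoping gives
$$f=h+\sum_S(a_S+o_S),\qquad 1_R\,q_Rfq_R=1_Rh+\sum_{S<R}(a_S+o_S). \tag{5}$$
Taking traces and using (4), we get
$$\|h\|_1+\sum_S\|a_S\|_1=\|f\|_1,\qquad \lambda\tau(p_S)\mu(S)\le\|a_S\|_1. \tag{6}$$
Hence the scalar weights
$$w_S(y)=\tau(a_S(y))+\lambda\tau(p_S)1_S(y)$$
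satisfy
$$\sum_S\int w_S\,d\mu\le2\|f\|_1. \tag{7}$$

## 3. The off-diagonal inequality

For a node $R$, put $O_R=\sum_{S\le R}o_S$. For a scalar function $\varphi$, put
$$\operatorname{osc}_Q\varphi(y)=\frac1{\mu(Q)}\int_Q|\varphi(y)-\varphi(y')|\,d\mu(y').$$

**Lemma 1.** *Fix a node $R$. Write $S^\sharp=\widehat S$ for $S<R$, and $R^\sharp=R$. For every $\varphi:R\to\mathbb C$ that is constant on leaves,*
$$\Big\|\int\varphi\,O_R\,d\mu\Big\|_{L_1(\mathcal M)}\le50\sum_{S\le R}\int_S w_S\,\operatorname{osc}_{S^\sharp}\varphi\;d\mu .$$

*Proof.* **Step 1: reduction to sets.** It suffices to treat real $\varphi$, with constant $25$. The function $O_R$ has mean zero and is supported on finitely many leaves. Therefore
$$\int\varphi\,O_R\,d\mu=\int_{\mathbb R}\Big(\int_{\{\varphi>t\}}O_R\,d\mu\Big)dt.$$
Also
$$\operatorname{osc}_Q\varphi=\int_{\mathbb R}\operatorname{osc}_Q1_{\{\varphi>t\}}\,dt .$$
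So we may assume that $\varphi=1_E$, where $E\subset R$ is a union of leaves.

**Step 2: a colouring.** We give each $S\le R$ a colour $c_S\in\{0,1\}$, working downwards from $R$. Once $c_S$ is defined, put
$$W_S=\{y\in S:\ 1_E(y)\ne c_S\},$$
and call $S$ a *switch* if $\mu(W_S)>\frac45\mu(S)$. Choose $c_R$ so that $\mu(W_R)\le\frac12\mu(R)$. The children of $S$ receive the colour $1-c_S$ if $S$ is a switch, and the colour $c_S$ otherwise.

In every case the set $\{1_E=c_S\}$ occupies at least one fifth of $S^\sharp$. Hence $1_{W_S}\le5\operatorname{osc}_{S^\sharp}1_E$ on $S$. It therefore suffices to prove
$$\Big\|\int_EO_R\,d\mu\Big\|_1\le5\sum_{S\le R}\int_{W_S}w_S\,d\mu. \tag{8}$$

For $j\ge1$, let $\mathcal U_j(S)$ be the set of switches $U\le S$ such that the path from $S$ to $U$, both ends included, contains exactly $j$ switches. The members of $\mathcal U_j(S)$ are pairwise disjoint. We claim that
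$$\sum_{U\in\mathcal U_j(S)}\mu(U)\le5\cdot4^{-j}\mu(W_S). \tag{9}$$

If $U\in\mathcal U_1(S)$, then $c_U=c_S$, so $\mu(U)\le\frac54\mu(W_S\cap U)$. This proves (9) for $j=1$.

Now let $U\in\mathcal U_j(S)$. The members $U'$ of $\mathcal U_{j+1}(S)$ below $U$ have colour $1-c_U$, so $W_{U'}\subset U\setminus W_U$. Their total measure is at most $\frac54\mu(U\setminus W_U)\le\frac14\mu(U)$. The claim follows by induction.

**Step 3: an identity for the projections.** For $y\in R$, let
$$I(y)=\{S\le R:\ y\in W_S\}.$$
Fix $S\in I(y)$, and let $L$ be the leaf containing $y$. Let $U_1>\dots>U_m$ be the switches on the path from $S$ to $L$, both ends included. Then $U_j\in\mathcal U_j(S)$.

A node on this path belongs to $I(y)$ exactly when an even number of the $U_j$ lie strictly above it. Since $W_L$ is either $L$ or empty, $L$ is a switch exactly when $L\in I(y)$. So $m$ is odd, whether or not $L\in I(y)$.

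The members $S'<S$ of $I(y)$ are thus the nodes on the path with $U_1\le S'<S$ or $U_{2i+1}\le S'<U_{2i}$ for some $i$. Their projections $p_{S'}$ add up to
$$(q_S-q_{U_1})+(q_{U_2}-q_{U_3})+\dots+(q_{U_{m-1}}-q_{U_m}).$$
Consequently, for $y\in W_S$,
$$q_S=\sum_{\substack{S'\in I(y)\\ S'<S}}p_{S'}+\sum_{j\ge1}(-1)^{j-1}\sum_{U\in\mathcal U_j(S)}1_U(y)\,q_U. \tag{10}$$

Put $\sigma=2\cdot1_E-1$. On $S$ we have $1_E-c_S=\sigma1_{W_S}$, and on $W_S$ the function $\sigma$ equals the constant $1-2c_S$. Since each $o_S$ has mean zero,
$$\int_EO_R\,d\mu=\sum_{S\le R}\int(1_E-c_S)\,o_S\,d\mu=\sum_{S\le R}\int_{W_S}\sigma\,(p_Sfq_S+q_Sfp_S)\,d\mu .$$
Substituting (10), we obtain $\int_EO_R\,d\mu=P+Z+Z^*$, where
$$P=\int_R\sigma(y)\sum_{\substack{S,S'\in I(y)\\S\ne S'}}p_Sf(y)p_{S'}\,d\mu(y),$$
$$Z=\sum_{S\le R}(1-2c_S)\sum_{j\ge1}(-1)^{j-1}\sum_{U\in\mathcal U_j(S)}p_S\Big(\int_{W_S\cap U}f\,d\mu\Big)q_U .$$

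**Step 4: the estimates.** Put
$$m_S=\int_{W_S}\tau(a_S)\,d\mu,\qquad \ell_S=\lambda\tau(p_S)\mu(W_S),$$
so that $m_S+\ell_S=\int_{W_S}w_S\,d\mu$.

Let $\pi(y)$ be the projection $\sum_{S\in I(y)}p_S$. The inner sum in $P$ equals
$$\pi(y)f(y)\pi(y)-\sum_{S\in I(y)}a_S(y).$$
Both terms are positive, and both have trace $\sum_{S\in I(y)}\tau(a_S(y))$. Hence
$$\|P\|_1\le2\sum_{S\le R}m_S .$$

For $Z$ we use Hölder's inequality as in [CCP]. Let $F=\int_{W_S\cap U}f\,d\mu$. Then $0\le F\le\mu(U)f_U$, so $q_UFq_U\le\lambda\mu(U)$ by (4). Therefore
$$\|p_SFq_U\|_1\le\|p_S\|_2\,\|p_SF^{1/2}\|_2\,\|F^{1/2}q_U\|_\infty\le\Big(\int_{W_S\cap U}\tau(a_S)\,d\mu\Big)^{1/2}\big(\lambda\tau(p_S)\mu(U)\big)^{1/2}.$$
Sum over the disjoint sets $U\in\mathcal U_j(S)$. By Cauchy–Schwarz and (9), the sum is at most $\sqrt5\,2^{-j}(m_S\ell_S)^{1/2}$. Summing over $j$ and $S$ gives
$$\|Z\|_1\le\sqrt5\sum_{S\le R}(m_S\ell_S)^{1/2}\le\frac{\sqrt5}2\sum_{S\le R}(m_S+\ell_S).$$
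Since $2+\sqrt5<5$, this proves (8). $\square$

## 4. The decomposition and the proof of Theorem C

Define a projection-valued simple function on $Y$ by
$$\zeta(x)=1-\bigvee_{S:\ x\in S^*}p_S .$$
It satisfies
$$\operatorname{tr}(1-\zeta)\le\sum_S\nu(S^*)\tau(p_S). \tag{11}$$

**Proposition 2.** *There is a decomposition $f=g+b$ with*
$$g\ge0,\qquad\|g\|_1\le\|f\|_1,\qquad\|g\|_2^2\le2\lambda\|f\|_1,$$
*such that every linear map $T$ satisfying (2) obeys*
$$\|\zeta\,(Tb)\,\zeta\|_1\le402\,H\|f\|_1. \tag{12}$$
*If $\mu(\widehat S)\le\rho\mu(S)$ for all $S\ne\Omega$, where $\rho\ge1$, there is also such a decomposition with the $L_2$ bound replaced by $g\le\rho\lambda$.*

*Proof.* **The good part.** As in [LMP, CCP], we spread the diagonal terms over parents:
$$g=h+\sum_{S\ne\Omega}u_{\widehat S}\otimes\int a_S\,d\mu .$$
Then $g\ge0$, and $\|g\|_1\le\|f\|_1$ by (6).

Write $g=\sum_{i=0}^Ng_i$, where $g_N=h$ and, for $i<N$, $g_i$ collects the terms with $S\in\mathcal T_{i+1}$. Each $g_i$ is positive and constant on the nodes of level $i$. By (5) and (4), the average of $\sum_{j\ge i}g_j$ over $R\in\mathcal T_i$ is $q_Rf_Rq_R\le\lambda$. Hence
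$$\|g\|_2^2\le2\sum_i\int\tau\Big(g_i\sum_{j\ge i}g_j\Big)d\mu\le2\lambda\sum_i\|g_i\|_1\le2\lambda\|f\|_1 .$$

**The bad part.** We have $b=\sum_S(b_S+o_S)$, where $b_\Omega=a_\Omega$ and, for $S\ne\Omega$,
$$b_S=a_S-u_{\widehat S}\otimes\int a_S\,d\mu=\sum_{L\le S,\ L\text{ leaf}}(u_L-u_{\widehat S})\otimes\mu(L)\,p_Sf_Lp_S .$$
The functions $b_S$ and $o_S$ take values in the linear space $p_S\mathcal M+\mathcal Mp_S$. So do $Tb_S$ and $To_S$, because $T$ acts only on the scalar factor. Thus $\zeta(Tb_S)\zeta$ and $\zeta(To_S)\zeta$ vanish on $S^*$. In particular the root contributes nothing. By (2) and (6),
$$\sum_S\|\zeta(Tb_S)\zeta\|_1\le H\sum_S\|a_S\|_1\le H\|f\|_1. \tag{13}$$

For the off-diagonal terms, fix $x\in Y$ outside a null set. Define $\varphi_x(y)=Tu_L(x)$ for $y$ in the leaf $L$. Then $To_S(x)=\int\varphi_xo_S\,d\mu$ for every $S$.

The family $\{S:x\notin S^*\}$ is closed under passing to descendants. Let $\mathcal R(x)$ be the set of its maximal nodes. Then
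$$\zeta(x)\,TO_\Omega(x)\,\zeta(x)=\zeta(x)\Big(\sum_{R\in\mathcal R(x)}\int\varphi_xO_R\,d\mu\Big)\zeta(x).$$
Apply Lemma 1 to each $R\in\mathcal R(x)$. The node $S^\sharp$ is either $S$ or $\widehat S$. It satisfies $S^\sharp\le R$, so $x$ lies outside its halo. Therefore
$$\|\zeta(x)TO_\Omega(x)\zeta(x)\|_{L_1(\mathcal M)}\le50\sum_{S\ne\Omega}\ \sum_{Q\in\{S,\widehat S\}}1_{Y\setminus Q^*}(x)\int_Sw_S\operatorname{osc}_Q\varphi_x\,d\mu .$$
For $y\in Q$, Tonelli's theorem and (3) give
$$\int_{Y\setminus Q^*}\operatorname{osc}_Q\varphi_x(y)\,d\nu(x)\le2H.$$
Integrating in $x$ and using (7), we get
$$\|\zeta(TO_\Omega)\zeta\|_1\le200H\sum_S\int w_S\,d\mu\le400H\|f\|_1 .$$
Together with (13), this proves (12).

**The regular case.** Replace $u_{\widehat S}$ by $u_S$ in the definitions of $g$ and $b_S$. By (3), the estimate (13) then holds with $2H$ in place of $H$. The off-diagonal terms are unchanged. Now
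$$g=h+\sum_{S\ne\Omega}1_S\,p_Sf_Sp_S,\qquad p_Sf_Sp_S\le\rho\,p_Sq_{\widehat S}f_{\widehat S}q_{\widehat S}p_S\le\rho\lambda p_S.$$
Also $h\le\lambda$, and at each point the summands of $g$ have orthogonal supports. So $g\le\rho\lambda$. $\square$

**Proof of Theorem C.** We may assume $T\ne0$. Let $f$ be positive and elementary, and write
$$Tf=Tg+\zeta(Tb)\zeta+(1-\zeta)Tb+\zeta(Tb)(1-\zeta).$$
By (11) and (6), $\operatorname{tr}(1-\zeta)\le\beta\|f\|_1/\lambda$. Since $L_2(\mathcal M)$ is a Hilbert space, $\|Tg\|_2\le\|T\|_{2\to2}\|g\|_2$. Hence
$$\omega(Tf,2s)\le\Big(\frac{2\lambda\|T\|_{2\to2}^2}{s^2}+\frac{402H}s+\frac{2\beta}\lambda\Big)\|f\|_1 .$$
Taking $\lambda=s\sqrt\beta/\|T\|_{2\to2}$ proves the theorem for such $f$.

Every elementary $f$ has the form $f_1-f_2+if_3-if_4$, with $f_j$ positive and elementary and $\|f_j\|_1\le\|f\|_1$. This gives the result for all elementary functions.

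By martingale convergence, any $f\in L_\infty(\Omega)\otimes\mathcal S$ is a limit, in both $L_1$ and $L_2$, of elementary functions $f^{(j)}$. The estimate passes to the limit because
$$\omega(Tf,2s)\le\omega(Tf^{(j)},s)+s^{-2}\|T(f-f^{(j)})\|_2^2 .\qquad\square$$

## 5. Proof of Theorem A

We construct a tree whose nodes have measure comparable to that of their halos. The construction is a simplified version of the David–Mattila lattice [DM]. The idea of keeping only its doubling cells comes from [CP].

In case (a), $X$ is geometrically doubling, and we put $V(x,r)=\mu(B(x,r))$. All balls are open. Set
$$\Lambda=10\kappa+5,\qquad\delta=\frac1{4\Lambda},\qquad r_j=\delta^j .$$
Choose $C_1\ge1$ such that $V(x,r/\delta)\le C_1V(x,r)$ for all $x$ and $r$. Choose $C_2$ such that a ball of radius $4r$ contains at most $C_2$ points at mutual distances at least $\delta r/4$. Put $\beta=2\max(C_1,C_2)$.

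Call a point $z$ *$j$-regular* if
$$\mu(B(z,\Lambda r_j))\le\beta\mu(B(z,r_j)).$$
In case (a), every point is $j$-regular for every $j$.

Fix $x_0$ with $\mu(B(x_0,1))>0$. This point is $j$-regular for infinitely many $j<0$. Otherwise $\mu(B(x_0,r_{-m}))$ would grow at least like $\beta^m$, whereas it is at most $C_1^mV(x_0,1)$. Fix such an index $j_0<0$, with $|j_0|$ so large that $B(x_0,r_{j_0})$ contains the support of $f$.

### Cells

For $j\ge j_0$, let $G_j$ be a maximal $4r_j$-separated set of $j$-regular points, with $x_0\in G_{j_0}$. Let $J_j$ be a maximal $r_j/4$-separated subset of $X\setminus\bigcup_{z\in G_j}B(z,4r_j)$. By the maximality of $G_j$, no point of $J_j$ is $j$-regular.

The *vertices* of generation $j$ are the pairs $(z,j)$ with $z\in G_j\cup J_j$. A vertex is *regular* if $z\in G_j$. The predecessor of a vertex $(z',j+1)$ is chosen as follows:

- If $d(z',G_j)<4r_j$, take a point of $G_j$ nearest to $z'$.
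- Otherwise take a point of $J_j$ at distance less than $r_j/4$ from $z'$.

Each vertex has at most $C_2$ successors.

Given $x\in X$, the vertices $(z,j)$ with $d(x,z)<5r_j$ form a finite nonempty set in each generation. They are closed under taking predecessors, since $4r_j+5r_{j+1}<5r_j$. By König's lemma they contain an infinite branch. Enumerate the vertices, and let $(z_j(x),j)_{j\ge j_0}$ be the lexicographically first such branch.

The maps $z_j$ are Borel. Indeed, a vertex lies on such a branch exactly when it has, in every later generation $m$, a descendant $(z,m)$ with $d(x,z)<5r_m$.

To the vertex $(z,j)$ attach the *cell* and halo
$$\Delta=\{x:z_j(x)=z\}\subset B(z,5r_j),\qquad\Delta^*=B(z,\Lambda r_j).$$
The cells form nested partitions of $X$. The halos are nested too, since $4+\Lambda\delta\le\Lambda$. We need two further properties.

**(P1)** *If $\Delta$ is regular, then $B(z,r_j)\subset\Delta$, and hence $\mu(\Delta^*)\le\beta\mu(\Delta)$.*

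Indeed, $x\in B(z,r_j)$ implies $d(z_{j+1}(x),z)<2r_j$. So $z$ is the unique point of $G_j$ nearest to $z_{j+1}(x)$.

**(P2)** *If $\Delta$ is not regular and $\Delta_1$ is a successor of $\Delta$, then $\mu(\Delta_1^*)\le\beta^{-1}\mu(\Delta^*)$.*

Indeed, $\Delta_1^*\subset B(z,r_j/4+\Lambda r_{j+1})\subset B(z,r_j)$, and $z$ is not $j$-regular.

Let $\Delta$ be a cell of generation $j$. By (P2), the points of $\Delta$ whose cells of generations $j,\dots,j+m-1$ are all irregular form a set of measure at most $(C_2/\beta)^m\mu(\Delta^*)$. Hence almost every point lies in infinitely many regular cells.

### The tree

Let $\Omega$ be the cell of $(x_0,j_0)$, and let $Y=\Omega^*$ with the measure $\mu$. By (P1), $\Omega$ contains the support of $f$.

The nodes are $\Omega$ and its regular descendants of positive measure. The parent of a node is its nearest regular proper ancestor. Each level partitions $\Omega$ up to a null set. The diameters tend to zero, so the levels generate the Borel sets of $\Omega$ modulo null sets. By (P1), $\mu(Q^*)\le\beta\mu(Q)$ for every node $Q$.

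### Verification of (2)

Let $Q$ be a node of generation $j$. If $y,y'\in Q$ and $x\notin Q^*$, then $d(x,y)>10\kappa r_j>\kappa d(y,y')$. Averaging (1) gives
$$\int_{X\setminus Q^*}|T(u_L-u_{L'})|\,d\mu\le H\qquad(L,L'\le Q).$$
Apply this to $u_L-u_Q$ outside $Q^*$, and to $u_Q-u_{\widehat Q}$ outside $\widehat Q^{\,*}$. For $L\le Q\ne\Omega$ we obtain
$$\int_{X\setminus Q^*}|T(u_L-u_{\widehat Q})|\,d\mu\le2H+\int_{\widehat Q^*}|Tu_{\widehat Q}|\,d\mu+\int_{\widehat Q^*\setminus Q^*}|Tu_Q|\,d\mu. \tag{14}$$
By Cauchy–Schwarz, the first integral on the right is at most $\sqrt\beta\,\|T\|_{2\to2}$. It remains to bound the second.

*Case (a).* All cells are regular, so $\widehat Q$ is the predecessor of $Q$. If $Q$ is the cell of $(z,j)$, then $\widehat Q^{\,*}\subset B(z,r_{j-2})$. By (P1), $\mu(\widehat Q^{\,*})\le C_1^2\mu(Q)$. Cauchy–Schwarz bounds the integral by $C_1\|T\|_{2\to2}$.

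*Case (b).* Let $\widehat Q=\Delta_0\supset\Delta_1\supset\dots\supset\Delta_m=Q$ be the chain of cells from $\widehat Q$ to $Q$, of generations $j,\dots,j+m$. The cells $\Delta_1,\dots,\Delta_{m-1}$ are irregular. So (P2) gives
$$\mu(\Delta_i^*)\le\beta^{1-i}\mu(\Delta_0^*)\qquad(0\le i\le m).$$
Fix $y\in Q$. If $x\notin\Delta_{i+1}^*$, then $d(x,y)\ge r_{j+i+1}$. Moreover,
$$\mu(\Delta_0^*)\le V(y,r_{j-1})\le C_1^{\,i+2}V(y,r_{j+i+1}).$$
The size condition now gives
$$\int_{\widehat Q^*\setminus Q^*}|k(x,y)|\,d\mu(x)\le A\sum_{i=0}^{m-1}\frac{\mu(\Delta_i^*)}{V(y,r_{j+i+1})}\le A\sum_{i\ge0}\beta^{1-i}C_1^{\,i+2}\le2\beta C_1^2A .$$
Averaging over $y\in Q$ bounds the last integral in (14).

In both cases (2) holds with constant $C(\|T\|_{2\to2}+H+A)$. Theorem C yields
$$s\int_{B(x_0,\Lambda r_{j_0})}\tau\big(1_{(s,\infty)}(|Tf(x)|)\big)\,d\mu(x)\le C(\|T\|_{2\to2}+H+A)\|f\|_1,$$
with $C$ independent of $j_0$. Letting $j_0\to-\infty$ through the admissible indices completes the proof. $\square$

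## 6. Proof of Theorem B

We use the noncommutative Hardy–Littlewood inequality [Me, HLW]. It states that the averaging operators $M_r$ over balls of radius $r$ in $\mathbb R^n$ form a family of weak type $(1,1)$, with a constant depending only on $n$.

Fix $\lambda>0$. First let $f\ge0$ be a finite sum of terms $1_L\otimes f_L$ over dyadic cubes $L$ of one size, with $f_L\in\mathcal S$. Take the dyadic tree of $\Omega=[-2^m,2^m)^n$, with $m$ so large that $\Omega$ contains these cubes and $f_\Omega\le\lambda$. Then $p_\Omega=0$.

Put $\Omega^*=\mathbb R^n$. For every other node, let $Q^*$ be the concentric dilate $20\sqrt n\,Q$. By (11) and (6),
$$\operatorname{tr}(1-\zeta)\le C_n\|f\|_1/\lambda .$$
Let $f=g+b$ be the regular decomposition of Proposition 2, so that $0\le g\le2^n\lambda$.

**The good part.** By hypothesis there is a projection $e_0$ such that
$$\sup_\varepsilon\|e_0(T_\varepsilon g)e_0\|_\infty\le K\lambda,\qquad\operatorname{tr}(1-e_0)\le\lambda^{-p}\|g\|_p^p\le2^{n(p-1)}\|f\|_1/\lambda .$$

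**The bad part.** Only the size condition and (1) are used here. We may therefore treat the real and imaginary parts of $k$ separately, and we assume that $k$ is real.

Let $\eta$ equal $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and be affine on $[1,2]$. For $j\in\mathbb Z$, put $\psi_j(t)=\eta(2^{-j}t)-\eta(2^{-j-1}t)$. Then
$$\psi_j\ge0,\qquad\sum_{j\ge i}\psi_j(t)=\eta(2^{-i}t),\qquad\sum_j|\psi_j'(t)|\le4/t\quad\text{a.e.}$$
Let $T^j$ be the operator with kernel $k_j(x,y)=k(x,y)\psi_j(|x-y|)$. For $|x-y|>2|y-y'|$,
$$\sum_j|k_j(x,y)-k_j(x,y')|\le|k(x,y)-k(x,y')|+\frac{8A|y-y'|}{|x-y|^{n+1}} .$$
The condition $|x-y|>2|y-y'|$ holds whenever $y,y'\in\widehat Q$ and $x\notin Q^*$. So the map $a\mapsto(T^ja)_j$ satisfies (2) on $\mathbb R^n\times\mathbb Z$, with halos $Q^*\times\mathbb Z$ and constant $H+C_nA$.

The associated projection is $\zeta(x)$, independently of $j$. Proposition 2 requires no bound on the measures of the halos, so it gives
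$$G:=\sum_j|\zeta(T^jb)\zeta|\in L_1,\qquad\|G\|_1\le C_n(H+A)\|f\|_1 .$$

Let $2^i\le\varepsilon<2^{i+1}$. The kernel of $T_\varepsilon-\sum_{j\ge i}T^j$ is bounded in absolute value by $A2^{-in}1_{\{|x-y|\le2^{i+1}\}}$. Since $b=f-g$ with $f,g\ge0$,
$$\pm\,\zeta(T_\varepsilon b)\zeta\le G+C_nA\,\zeta\,M_{2^{i+1}}(f+g)\,\zeta .$$

Let $e_1=1_{[0,(H+A)\lambda]}(G)$. Let $e_2$ be given by the Hardy–Littlewood inequality for $f+g$ at height $\lambda$. The projection $e=\zeta\wedge e_0\wedge e_1\wedge e_2$ satisfies
$$\sup_\varepsilon\|e(T_\varepsilon f)e\|_\infty\le C_n(A+H+K)\lambda,\qquad\operatorname{tr}(1-e)\le C_{n,p}\|f\|_1/\lambda .$$
Splitting into four positive parts removes the assumption $f\ge0$.

**General $f$.** Write $f\in L_1$ as $\sum_{i\ge1}f_i$, where the $f_i$ are dyadic step functions of the kind just treated and $\|f_i\|_1\le C4^{-i}\|f\|_1$. Apply the estimate to $f_i$ at height $2^{-i}\lambda$, and take the infimum of the resulting projections. The kernel of $T_\varepsilon$ is bounded, so $\sum_iT_\varepsilon f_i(x)$ converges to $T_\varepsilon f(x)$ in $L_1(\mathcal M)$ for every $x$. Bounds in operator norm pass to such limits. Rescaling $\lambda$ finishes the proof. $\square$

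## 7. Two further consequences

The first concerns square functions, in randomized form. For Lipschitz kernels on $\mathbb R^n$, weak type estimates for square functions are due to Mei and Parcet [MP].

**Corollary 3.** *Let $T_1,\dots,T_m$ have kernels $k_1,\dots,k_m$, and suppose that $\sum_j\|T_ja\|_2^2\le K^2\|a\|_2^2$. Assume (1) and either (a) or (b) of Theorem A for $k=(k_j)_j$, with absolute values replaced by $\ell_2$ norms. Let $\varepsilon_j$ be independent random signs. Then, on $X\times\{\pm1\}^m$,*
$$\Big\|\sum_j\varepsilon_jT_jf\Big\|_{1,\infty}\le C(K+H+A)\|f\|_1,$$
*with $C$ independent of $m$ and $\mathcal M$.*

*Proof.* Repeat Section 5 for $Ta=\sum_j\varepsilon_jT_ja$, with halos $Q^*\times\{\pm1\}^m$. The kernel estimates carry over because $\mathbb E|\sum_j\varepsilon_jc_j|\le\|c\|_{\ell_2}$. $\square$

The second returns to the setting of [CMP], where there is no growth or size condition. It applies to filtrations of the kind constructed there for the measures $e^{\pm|x|^\alpha}dx$.

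**Corollary 4.** *Let $\mathcal P_1,\mathcal P_2,\dots$ be refining countable partitions of $(X,d,\mu)$ into bounded sets of positive measure, generating the Borel sets modulo null sets. Put $Q^*=\{x:d(x,Q)\le\kappa\operatorname{diam}Q\}$. Suppose that $\mu(Q^*)\le\beta\mu(Q)$ for all atoms $Q$, and that $\mu(\widehat Q)\le\rho\mu(Q)$ for all atoms below the first level. Let $\mathsf E$ be the conditional expectation onto $\sigma(\mathcal P_1)$. If $T$ is bounded on $L_2(\mu)$ and its kernel satisfies (1), then*
$$\|T(f-\mathsf Ef)\|_{1,\infty}\le C\big(\sqrt{\beta\rho}\,\|T\|_{2\to2}+H\big)\|f\|_1 .$$

*Proof.* By density, assume that $f$ is supported on finitely many atoms of $\mathcal P_1$. Let $\Omega$ be a finite union of such atoms containing the support, and let $Y$ be the union of their halos. We apply Theorem C to $T(\mathrm{id}-\mathsf E)$.

For $Q\in\mathcal P_1$ we have $(\mathrm{id}-\mathsf E)(u_L-u_\Omega)=u_L-u_Q$, so (2) follows from (1). For deeper $Q$ we have $\mathsf E(u_L-u_{\widehat Q})=0$. Then (14) and Cauchy–Schwarz give (2) with constant $2H+2\sqrt{\beta\rho}\,\|T\|_{2\to2}$. Finally, let $\Omega$ increase to $X$. $\square$

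The Gaussian example in Section 1 shows that the term $\mathsf Ef$ cannot be omitted.

## References

[Ca] L. Cadilhac, *Weak boundedness of Calderón–Zygmund operators on noncommutative $L_1$-spaces*, J. Funct. Anal. 274 (2018).

[CCP] L. Cadilhac, J. M. Conde-Alonso, J. Parcet, *Spectral multipliers in group algebras and noncommutative Calderón–Zygmund theory*, J. Math. Pures Appl. 163 (2022); arXiv:2105.05036.

[CMP] J. M. Conde-Alonso, T. Mei, J. Parcet, *Large BMO spaces vs interpolation*, Anal. PDE 8 (2015); arXiv:1407.2472.

[CP] J. M. Conde-Alonso, J. Parcet, *Nondoubling Calderón–Zygmund theory: a dyadic approach*, J. Fourier Anal. Appl. 25 (2019); arXiv:1604.03711.

[Cu] I. Cuculescu, *Martingales on von Neumann algebras*, J. Multivariate Anal. 1 (1971).

[DM] G. David, P. Mattila, *Removable sets for Lipschitz harmonic functions in the plane*, Rev. Mat. Iberoam. 16 (2000).

[FK] T. Fack, H. Kosaki, *Generalized $s$-numbers of $\tau$-measurable operators*, Pacific J. Math. 123 (1986).

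[HLW] G. Hong, B. Liao, S. Wang, *Noncommutative maximal ergodic inequalities associated with doubling conditions*, Duke Math. J. 170 (2021).

[HLX] G. Hong, X. Lai, B. Xu, *Maximal singular integral operators acting on noncommutative $L_p$-spaces*, Math. Ann. 386 (2023); arXiv:2009.03827.

[HWWX] G. Hong, L. Wang, X. Wang, B. Xu, *Noncommutative maximal weak type $(1,1)$ estimates for convolution operators under $L_1$-Hörmander conditions*, arXiv:2610.25761.

[Hy] T. Hytönen, *A framework for non-homogeneous analysis on metric spaces, and the RBMO space of Tolsa*, Publ. Mat. 54 (2010).

[LMP] L. D. López-Sánchez, J. M. Martell, J. Parcet, *Dyadic harmonic analysis beyond doubling measures*, Adv. Math. 267 (2014).

[LX] X. Lai, L. Xu, *Noncommutative weak type $(1,1)$ estimates for Calderón–Zygmund operators with a class of $L_1$-integral conditions*, arXiv:2512.06843.

[Me] T. Mei, *Operator valued Hardy spaces*, Mem. Amer. Math. Soc. 188 (2007), no. 881.

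[MP] T. Mei, J. Parcet, *Pseudo-localization of singular integrals and noncommutative Littlewood–Paley inequalities*, Int. Math. Res. Not. (2009), 1433–1487.

[Pa1] J. Parcet, *Pseudo-localization of singular integrals and noncommutative Calderón–Zygmund theory*, J. Funct. Anal. 256 (2009), 509–593.

[Pa2] J. Parcet, *The impact of Schur multipliers in harmonic analysis and operator algebras*, Proceedings of the ICM 2026; arXiv:2510.17732.
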